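\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\mt}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\numberwithin{equation}{section}

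\title{Quasidiagonality and Decomposition Rank Beyond Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group that is virtually nilpotent modulo a strongly irreducible normal subgroup $\Z^d$. We show that $C^*(G)$ is strongly quasidiagonal if and only if it has finite decomposition rank, if and only if the action on $\Z^d$ does not have rank one. This disproves a conjecture of Eckhardt and Wu. Along the way we determine which separable unital C*-algebras of finite nuclear dimension have finite decomposition rank.
\end{abstract}

\section{Introduction}

Hadwin \cite{Had} asked for which groups every unitary representation is quasidiagonal (QD). Eckhardt \cite{E1} proved that finitely generated, solvable, virtually nilpotent groups have this property. Finite decomposition rank is a stronger property \cite[Theorem 5.3]{KW}, and his theorem was later improved as follows.

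\begin{theorem}[Eckhardt, Gillaspy \& McKenney \cite{EGM}]\label{thm:EGM}
If $G$ is finitely generated and virtually nilpotent, then $\dr C^*(G)<\infty$.
\end{theorem}

Outside this class, Eckhardt \cite{E2} used Berend's theorem \cite{Ber} to find strongly QD groups $\Z^3\rtimes\Z^2$ of exponential growth. He also showed that $\Z^d\rtimes\Z$ is strongly QD only when it is virtually nilpotent. Nuclear dimension does not see this distinction.

\begin{theorem}[Eckhardt \& Wu \cite{EW}]\label{thm:EW}
If $G$ is virtually polycyclic, then $\dn C^*(G)$ is bounded by a finite function of the Hirsch length $h(G)$.
\end{theorem}

Eckhardt and Wu conjectured that the converse of Theorem \ref{thm:EGM} holds for finitely generated elementary amenable groups \cite[Conjecture II]{EW}. The polycyclic case had been raised in \cite[Question 5.3]{EM}. We show that the conjecture fails, and we find the exact condition for the following class of groups.

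A normal subgroup $M\cong\Z^d$ of $G$ is a \emph{plinth} if $M\otimes\Q$ is irreducible under every finite index subgroup of $G$. We also allow $M$ to be trivial.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group with a plinth $M$ such that $G/M$ is virtually nilpotent, and let $r=h(G/C_G(M))$. The following are equivalent.
\begin{enumerate}
\item $r\neq1$.
\item $C^*(G)$ has finite decomposition rank.
\item $C^*(G)$ is strongly QD.
\end{enumerate}
When they hold, $\dr C^*(G)\le 2\dn C^*(G)+1$, which is bounded in terms of $h(G)$.
\end{theorem}

The groups with $r=0$ are exactly the virtually nilpotent ones. For them (2) is Theorem \ref{thm:EGM}, which we use in the proof.

\begin{corollary}\label{cor:counter}
Let $K$ be a totally real cubic field and let $\Gamma\cong\Z^2$ be a group of units of $K$. Then $\mathcal O_K\rtimes\Gamma\cong\Z^3\rtimes\Z^2$ is not virtually nilpotent, and its C*-algebra has finite decomposition rank.
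\end{corollary}

Indeed, every unit of infinite order generates $K$, so $\mathcal O_K$ is a plinth with $r=2$.

The main tool is a general theorem, which addresses the question of Winter and Zacharias \cite[\S9]{WZ} of when finite nuclear dimension implies finite decomposition rank. Traces here may be unbounded (Definition \ref{def:trace}).

\begin{theorem}\label{thm:gen}
For a separable unital C*-algebra $A$ of finite nuclear dimension, the following are equivalent.
\begin{enumerate}
\item $\dr A<\infty$.
\item Every primitive quotient of $A$ has finite decomposition rank.
\item $A$ is strongly QD and all of its traces are QD.
\end{enumerate}
When they hold, $\dr A\le 2\dn A+1$.
\end{theorem}

By Theorem \ref{thm:EW}, this characterizes finite decomposition rank for \emph{all} virtually polycyclic groups. The simple case of Theorem \ref{thm:gen} is known; see \cite{MS,BBSTWW,TWW} and Lin's recent work \cite{Lin}. Brown, Carri\'on and White \cite{BCW} related QD traces to approximations with an unbounded number of colours.

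Theorem \ref{thm:main} might suggest that rank one plinths are the only obstruction among polycyclic groups. This is false.

\begin{proposition}\label{prop:sharp}
Let $K$ be a number field with $r+1\ge2$ archimedean places, and let $\Gamma\cong\Z^r$ have finite index in $\mathcal O_K^\times$. Then $(\mathcal O_K)^{r}\rtimes\Gamma$, with the diagonal action, is not strongly QD.
\end{proposition}

So using two copies of the plinth in Corollary \ref{cor:counter} destroys even strong quasidiagonality. We do not have an algebraic criterion for all virtually polycyclic groups, and we leave the following open.

\begin{question}
Does every strongly QD virtually polycyclic group have finite decomposition rank?
\end{question}

In Section \ref{sec:gen} we prove Theorem \ref{thm:gen} and a F\o lner criterion for a trace to be QD. In Section \ref{sec:tori} we produce F\o lner sets for invariant measures on the torus $\widehat M$. Section \ref{sec:red} reduces Theorem \ref{thm:main} to these results and proves Proposition \ref{prop:sharp}.

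\subsection{Definitions and Notation}

A representation $\pi$ on a separable Hilbert space is \textbf{QD} if some finite rank projections increase to $1$ and asymptotically commute in norm with each $\pi(a)$. An algebra is \textbf{strongly QD} if all such representations are QD. By Voiculescu's theorem it suffices to check the irreducible ones. In a QD representation every Fredholm matrix over the range has index zero.

We abbreviate completely positive (contractive) to c.p.\ (c.p.c.). One has $\dn A\le n$ if $\mathrm{id}_A$ is a point-norm limit of maps $\varphi\psi$, where $\psi:A\to F^0\oplus\dots\oplus F^n$ is c.p.c., the $F^i$ are finite dimensional, and each $\varphi|_{F^i}$ is c.p.c.\ of order zero. One has $\dr A\le n$ if $\varphi$ can also be taken contractive. Both invariants pass to quotients and matrix algebras. We may take $\psi$ asymptotically of order zero in the first case \cite[Proposition 3.2]{WZ}, and asymptotically multiplicative in the second \cite[Proposition 5.1]{KW}.

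\begin{definition}\label{def:trace}
Let $\mn$ be a von Neumann algebra with a faithful normal semifinite trace $\tau$. An element $a\in\mn_+$ is \textbf{$\tau$-compact} if $\tau((a-\gamma)_+)<\infty$ for all $\gamma>0$. A separable C*-algebra $A\subseteq\mn$ is \textbf{$\tau$-QD} if there are asymptotically multiplicative c.p.c.\ maps $\sigma_k:A\to M_{n_k}$ and numbers $\lambda_k>0$ such that
\begin{equation}\label{eq:qd}
\lambda_k\Tr\big((\sigma_k(a)-\gamma)_+\big)\longrightarrow\tau\big((a-\gamma)_+\big)
\end{equation}
for all $\tau$-compact $a\in A_+$ and all $\gamma>0$. We say that \textbf{all traces of $A$ are QD} if $\pi(A)$ is $\tau$-QD for every such $(\mn,\tau)$ and every $*$-homomorphism $\pi:A\to\mn$.
\end{definition}

The $\tau$-compact elements form the positive cone of a closed ideal. The right side of \eqref{eq:qd} is continuous in $\gamma$, and a norm perturbation of $a$ changes either side by at most a corresponding shift of $\gamma$. So it suffices to check \eqref{eq:qd} for a countable dense set of pairs $(a,\gamma)$, approximately and finitely many at a time. It follows that being $\tau$-QD passes to finite direct sums (take suitable multiples of the maps) and to closures of increasing unions (use Arveson's extension theorem).

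\section{Quasidiagonal Traces and Decomposition Rank}\label{sec:gen}

The idea is to approximate an almost central finite rank operator by a sum of two almost central operators with few eigenvalues. The use of two colours, and of excision \cite{AAP} to repair tracially small errors, comes from Matui and Sato \cite{MS}; see also \cite{BBSTWW}. Without simplicity, ranks of many different orders of magnitude have to be handled together.

\subsection{Ultrapowers}\label{sec:ultra}

Fix a free ultrafilter $\omega$, and let $\mb$ be the norm ultrapower of $B(\mh)$, where $\mh=\ell^2$. A projection in $\mb$ is \emph{finite} if it is represented by finite rank projections. Its \emph{rank} lies in the ultrapower of $\{0,1,2,\dots\}$. A rank is \emph{infinite} if it exceeds every constant. We write $s\ll s'$ if $ks\le s'$ for all $k\in\mathbb N$. Let $J_s$ be the closed ideal generated by a projection of rank $s$.

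For an infinite rank $R=(R_n)$, the formula
\[
\tau_R(y)=\sup_{\gamma>0}\lim_{n\to\omega}R_n^{-1}\Tr((y_n-\gamma)_+)
\]
defines a lower semicontinuous trace on $\mb_+$ (cf.\ \cite[Lemma 3.1]{ERS}). A positive $y$ lies in $J_R$ exactly when all $\tau_R((y-\gamma)_+)$ are finite. The trace $\tau_R$ vanishes on $J_s$ for $s\ll R$. Conversely, countably many positive elements of trace zero lie in a common $J_s$, with $s$ infinite and $s\ll R$.

By \emph{saturation} we mean the usual diagonal argument: countably many conditions on bounded variables or finite projections can be satisfied exactly if each finite subset can be satisfied approximately. Our conditions are norm estimates, rank inequalities, and estimates for $\tau_R$ on elements represented with rank $O(R)$.

Through Proposition \ref{prop:two} we fix the following data.
\begin{itemize}
\item $A$ is separable, unital, nuclear and strongly QD, and all its traces are QD.
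\item $\pi:A\to\mb$ is a unital $*$-homomorphism.
\item $W\in\mb$ commutes with $\pi(A)$ and is represented by finite rank positive contractions.
\end{itemize}
Put $D=C([0,1],A)$, define $\theta:D\to\mb$ by $\theta(f\otimes a)=f(W)\pi(a)$, and let $\mc=\theta(D)'\cap\mb$. Note that $W$ is central in $\mc$.

\subsection{Reserves}\label{sec:res}

A \emph{reserve} for a pure state $\phi$ of $D$ is a nonzero finite projection $q$ with $q\theta(c)q=\phi(c)q$ for all $c\in D$. Then $Wq=tq$ for some $t$, the \emph{level} of $q$.

Let $(\rho,\xi)$ be the GNS representation of $\phi$. Sending the rank one operator $|\rho(a)\xi\rangle\langle\rho(b)\xi|$ to $\theta(a)q\theta(b)^*$ defines a $*$-homomorphism from the compact operators to $\mb$, and it carries multiplication by $\rho(c)$ to multiplication by $\theta(c)$. Since $\rho$ is QD, we obtain finite projections $f_k$ in the closed span of $\theta(D)q\theta(D)$ with
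\begin{equation}\label{eq:fk}
\|[f_k,\theta(c)]\|\to0,\qquad f_k\theta(c)q\to\theta(c)q\qquad(c\in D).
\end{equation}

Call two reserves \emph{disjoint} if $q\theta(D)q'=0$. Orthogonal subprojections of one reserve are disjoint. By Kadison's transitivity theorem, so are reserves for inequivalent pure states. Conjugating by $\theta(u)$, with $u\in D$ unitary, turns a reserve for $\phi$ into a reserve for any prescribed equivalent state.

\begin{lemma}\label{lem:res}
Let $z\in\mc$ be a positive contraction, $c\in D_+$ and $s\ge1$. Suppose that $\inf_k\|z^k\theta(c)+J_s\|>0$. Then there is a reserve $q$, for a pure state $\phi$ with $\phi(c)>0$, such that $zq=q$ and $\rank q\gg s$.
\end{lemma}

\begin{proof}
Let $D_1=C^*(\theta(D),z)$. By hypothesis $\theta(c)$ is nonzero modulo the ideal generated by $D_1\cap J_s$ and $1-z$. Choose a pure state $\psi$ of $D_1$ that kills this ideal and has $\psi(\theta(c))>0$. Then $\phi=\psi\theta$ is pure.

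Let $L$ be the left kernel of $\psi$, and let $1-b$ be a strictly positive contraction in $L\cap L^*$. As $\psi(b)=1$, we have $\|b+J_s\|=1$. So for each $k$ there is a projection $q$ of rank $ks$ with $\|(1-b)q\|\le1/k$. Saturation gives $q$ with $bq=q$ and $\rank q\gg s$. Then $Lq=0$. Since $\ker\psi=L+L^*$, we get $qyq=\psi(y)q$ for all $y\in D_1$.
\end{proof}

We use a theorem of Kirchberg and R\o rdam \cite{KR}, in the form \cite[Theorem 2.5]{Gabe}. Let $\mathcal K$ be a convex cone of c.p.\ maps $D\to\mb$ that is closed under $\kappa\mapsto\sum_{i,j}b_i^*\kappa(a_i^*\,\cdot\,a_j)b_j$. As $D$ is nuclear, a c.p.\ map $\kappa$ lies in the point-norm closure of $\mathcal K$ if, for each $c\in D_+$, the element $\kappa(c)$ lies in the closed ideal generated by $\{\kappa'(c):\kappa'\in\mathcal K\}$.

\begin{lemma}\label{lem:dom}
Let $z_0,\dots,z_k\in\mc$ be orthogonal positive contractions. Call a reserve $q$ admissible if $z_jq=q$ for some $j$. Let $\kappa_1,\dots,\kappa_m:D\to\mb$ be c.p.\ maps and $t_1,\dots,t_m\in[0,1]$. Suppose that, for all $l$ and $c\in D_+$, the element $\kappa_l(c)$ lies in the closed span of those $J_s$ for which there is an admissible reserve of rank $\gg s$ and level $\ge t_l$ whose state is nonzero at $c$.

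Then for each finite $F\subseteq D$ and $\ve>0$ there are pairwise disjoint admissible reserves $q_{l,1},\dots,q_{l,n_l}$ $(1\le l\le m)$ of level $\ge t_l$, and elements $y_l\in\operatorname{span}\bigcup_i\theta(D)q_{l,i}\mb$, such that
\[
\|y_l^*\theta(c)y_l-\kappa_l(c)\|<\ve\qquad(c\in F).
\]
\end{lemma}

\begin{proof}
By the quoted theorem, $\kappa_l$ is approximated on $F$ by a finite sum of maps
\begin{equation}\label{eq:elem}
c\mapsto\sum_{i,j}b_i^*\,\phi(a_i^*ca_j)e\,b_j,
\end{equation}
where $e$ is a finite projection and $\phi$ has an admissible reserve of level $\ge t_l$ and rank $\gg\rank e$.

Group all these terms, for all $l$, according to the class of $\phi$ and the index $j$ witnessing admissibility. After changing the $a_i$ by a unitary, the terms in a group share one state. The largest reserve in a group contains orthogonal subprojections $q$, one for each term, with $\rank q=\rank e$. Reserves from different groups are disjoint. If $v^*v=e$ and $vv^*=q$, then \eqref{eq:elem} equals $y^*\theta(\cdot)y$ for $y=\sum_j\theta(a_j)vb_j$. Let $y_l$ be the sum of the elements $y$ belonging to $\kappa_l$. The cross terms vanish by disjointness.
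\end{proof}

\subsection{Sliced Projections}

A finite projection $p\in\mc$ is \emph{sliced} if, for each power $m$ of $2$, it is a sum of projections $p_1,\dots,p_m\in\mc$ with $\|(W-j/m)p_j\|\le1/m$. Orthogonal sums of sliced projections are sliced. By saturation, an increasing sequence of sliced projections has a sliced upper bound. All our results apply equally to $(1-p)\theta$ in the corner $(1-p)\mb(1-p)\cong\mb$.

\begin{lemma}\label{lem:half}
Let $R$ be infinite, $\tau=\tau_R$ and $I=\theta^{-1}(J_R)$. There is a sliced $p$ with $\tau(p\theta(c))=\frac12\tau(\theta(c))$ for all $c\in I_+$.
\end{lemma}

\begin{proof}
We may assume $\tau\theta\ne0$ on $I$. Let $\mn$ be the weak closure of $J_R$ in the GNS representation of $\tau$; it is acted on by $\mb$. It is a type II factor whose finite corners are tracial ultraproducts of matrix algebras. Let $\mn_0\subseteq\mn$ be the weak closure of $\theta(I)$. Cutting by its unit gives a homomorphism $c\mapsto\bar c$ from $D$ to $\mn_0$.

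\emph{Step 1: a sliced model.} Let $\widetilde D\subseteq\mn_0$ be generated by the image of $D$ and the spectral projections of the image of $W$ for dyadic intervals. It is the closure of an increasing union of finite direct sums of quotients of $A$, so it is $\tau$-QD. Take $\sigma_k,\lambda_k$ as in Definition \ref{def:trace}. Let $k(n)\to\infty$ slowly, and represent $\lfloor\lambda_{k(n)}R_n/2\rfloor$ copies of $\sigma_{k(n)}$ on $\mh$. This defines a $*$-homomorphism $\sigma:\widetilde D\to\mb$. Put $\theta'(c)=\sigma(\bar c)$ and $P=\theta'(1)$. Then $P$ is finite, $\theta'(I)\subseteq J_R$, and $\tau\theta'=\frac12\tau\theta$ on $I_+$.

Let $R'=R+\rank P$. If $c\notin I$, then for some $\gamma>0$ the number of singular values of $\theta(c)$ above $\gamma$ is $\gg R$. As $D$ is separable, we can let $k(n)$ grow so slowly that
\begin{equation}\label{eq:slow}
\theta(c)\notin J_{R'}\qquad\text{for all }c\in D\setminus I.
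\end{equation}

\emph{Step 2: a tracial intertwiner.} The maps $\theta|_I$ and $\theta'|_I$ induce normal embeddings $\iota,\iota':\mn_0\to\mn$ with $\tau\iota'=\frac12\tau\iota$. The algebra $\mn_0$ is injective with separable predual. Write it as a direct sum of algebras $\mn_i\bar\otimes B(\mh_i)$, with the trace finite on $\mn_i$. By Connes' theorem \cite{Con}, two trace preserving unital embeddings of $\mn_i$ in a tracial ultraproduct of matrix algebras are unitarily conjugate. Extending by matrix units, we find that $\iota'\oplus\iota'$ is conjugate to $\iota$. So there is $v\in\mn$ with $v^*v=\iota'(1)$ and $\theta(c)v=v\theta'(c)$ for all $c\in D$.

View $\mn$ as a summand of $J_R^{**}$, and approximate $v$ weak* by contractions $y\in J_RP$. Then $\theta(c)y-y\theta'(c)\to0$ weakly. After taking convex combinations, this holds in norm. By weak lower semicontinuity of the $2$-norm, $\tau((P-y^*y)\theta'((c-\gamma)_+))\to0$ for $c\in I_+$ and $\gamma>0$. Saturation gives a contraction $y_0\in\mb P$ with $\theta(c)y_0=y_0\theta'(c)$ for all $c$, such that the c.p.\ map
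\[
\kappa(c)=(P-y_0^*y_0)\theta'(c)
\]
has $\tau\kappa=0$ on $I_+$.

\emph{Step 3: completing $y_0$.} We check the hypothesis of Lemma \ref{lem:dom} for $\kappa$, with the single element $z=1-y_0y_0^*\in\mc$ and $t_1=0$. Let $c\in D_+$.
\begin{itemize}
\item If $c\notin I$, then $\kappa(c)$ and $1-z$ lie in $J_{R'}$. By \eqref{eq:slow}, Lemma \ref{lem:res} applies with $s=R'$.
\item If $c\in I$ and $\tau\theta(c)=0$, then $\bar c=0$, so $\kappa(c)=0$.
\item Otherwise $\kappa(c)\in J_s$ with $1\le s\ll R$, and some $c'=(c-\gamma)_+$ has $0<\tau\theta(c')<\infty$. For $g(x)=1-(1-x)^k$ we have
\[
\tau((1-z^k)\theta(c'))=\tau(g(y_0^*y_0)\theta'(c'))\le\tfrac12\tau\theta(c').
\]
Thus $\tau(z^k\theta(c'))\ge\frac12\tau\theta(c')$ for all $k$. As $\theta(c')$ is represented with rank $O(R)$, the norms $\|z^k\theta(c)+J_s\|$ are bounded below. So Lemma \ref{lem:res} applies.
\end{itemize}
Lemma \ref{lem:dom} gives $y$ with $y^*\theta(\cdot)y$ close to $\kappa$. Moreover $y_0^*\theta(D)y=0$, since $y_0^*q=0$ for admissible $q$. Hence $V=y_0+yP$ makes $V^*\theta(\cdot)V$ close to $\theta'$. By saturation we may assume $V^*\theta(\cdot)V=\theta'$. As $\theta'$ is multiplicative, $V$ is a partial isometry intertwining $\theta'$ and $\theta$. Take $p=VV^*$. It is sliced by the images of the dyadic projections under $V\sigma(\cdot)V^*$.
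\end{proof}

\begin{lemma}\label{lem:exh}
There is a sliced $p$ with the following property. For each $c\in D_+$ with $c(0)=0$, the element $(1-p)\theta(c)$ lies in the closed span of those $J_s$, $s\ge1$, that do not contain $\theta(c)$.
\end{lemma}

\begin{proof}
Fix such a $c$ and $\gamma>0$, and put $c'=(c-\gamma)_+$. We claim that there is a sliced $p$ such that
\begin{equation}\label{eq:claim}
(1-p)\theta(c')=0,\qquad\text{or}\qquad(1-p)\theta(c')\in J_s\not\ni\theta(c)\ \text{ for some }s\ge1.
\end{equation}
Represent $\theta(c)$ by positive compact operators, and let $R$ count their eigenvalues above $\gamma$.

If $R$ is infinite, then $\tau_R\theta(c')<\infty$. Apply Lemma \ref{lem:half} repeatedly to the remaining corner, and take a sliced upper bound $p$. Then $\tau_R((1-p)\theta(c'))=0$. So this element lies in some $J_s$ with $1\le s\ll R$, while $\theta(c)\notin J_s$ by the definition of $R$.

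If $R$ is finite, then $\theta(c')$ has finite rank on the Hilbert space ultrapower $\mh_\omega$. Its range generates a finite direct sum of irreducible subrepresentations of $D$. Each of these is QD, and $W$ is scalar on it. Finite rank projections on $\mh_\omega$ are finite projections of $\mb$. So saturation gives a sliced $p$ with $(1-p)\theta(c')=0$. This proves the claim.

Property \eqref{eq:claim} persists when $p$ is enlarged, and it holds for $\theta$ if it holds for a corner of $\theta$ cut by a sliced complement. Choose a countable dense set of elements $c$ that is closed under $c\mapsto(c-\gamma)_+$ for rational $\gamma$. Treat the pairs $(c,\gamma)$ one after another, each in the remaining corner, and take a sliced upper bound $p$. A general $c$ is a limit of members of the dense set that lie in the ideal generated by $c$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:two}
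For every $\ve>0$ there are positive contractions $W_1,W_2\in\mc$ with finite spectrum, lying in the hereditary subalgebra generated by $W$, such that $\|W-W_1-W_2\|<\ve$.
\end{proposition}

\begin{proof}
Take $p$ from Lemma \ref{lem:exh} and a power $m>5/\ve$ of $2$. Slice $p=p_1+\dots+p_m$ and put $p_0=1-p$. For $1\le l<m$, let $g_l$ be $0$ on $[0,l/m]$, $1$ on $[(l+1)/m,1]$, and linear in between. Put $\kappa_l(c)=p_0\theta(g_lc)$.

If $c\in D_+$ and $\theta(g_lc)\notin J_s$, then $p_j\theta(g_lc)\notin J_s$ for some $j$. Lemma \ref{lem:res} then gives a reserve under $p_j$, of rank $\gg s$ and level $\ge l/m$, whose state is nonzero at $c$. By Lemma \ref{lem:exh}, we can therefore apply Lemma \ref{lem:dom} with $z_j=p_j$ and $t_l=l/m$.

For each resulting reserve choose a projection as in \eqref{eq:fk}, and group these projections by $l$ and by level. Saturation gives orthogonal finite projections $q_{l,i}\in\mc$, for $l<i\le m$, and elements $y_l$, with the following properties. Each $q_{l,i}$ commutes with all $p_j$, and, writing $q_l=\sum_iq_{l,i}$,
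\[
\|(W-i/m)q_{l,i}\|\le1/m,\qquad y_l=q_ly_l,\qquad y_l^*\theta(c)y_l=g_l(W)p_0\theta(c).
\]
Expanding $(\theta(c)y_l-y_l\theta(c))^*(\theta(c)y_l-y_l\theta(c))$ shows that $y_l\in\mc$.

Put $q=\sum_lq_l$ and replace $y_l$ by $y_l(1-q)$. Then $x_l:=y_l^*y_l=g_l(W)p_0(1-q)$. The element $v_l=(1-x_l)^{1/2}(1-q)-y_l$ satisfies $v_l^*v_l=1-q$ and $v_l=(1-q+q_l)v_l$. Writing $w_l=y_l(1-x_l)^{1/2}$, we conclude that
\[
P_l=1-q+\sum_{j\ge l}q_j-v_lv_l^*=x_l+\sum_{j\ge l}q_j+w_l+w_l^*-y_ly_l^*
\]
is a projection in $\mc$.

For $j>l$ we have $x_lx_j=x_j$. Hence $P_l$ acts as a unit on $x_j$ and on all $q_i$ with $i\ge j$, so $P_l\ge P_j$. Also $w_l^*w_j=w_lw_j^*=0$ for $j\neq l$, so $\|\sum_l(w_l+w_l^*-y_ly_l^*)\|\le3$. Therefore $W_1=\frac1m\sum_lP_l$ has finite spectrum and lies within $3/m$ of
\[
(W-1/m)_+\,p_0(1-q)+\sum_l\frac lm\,q_l.
\]
Finally let
\[
W_2=\sum_{j\ge2}\frac jm\,p_j(1-q)+\sum_{l<i}\frac{i-l}m\,q_{l,i}.
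\]
Then $\|W-W_1-W_2\|\le5/m$. On each projection occurring in $W_1$ or $W_2$ we have $W\ge1/m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}

\begin{lemma}\label{lem:nec}
If $A$ is separable and $\dr A<\infty$, then all traces of $A$ are QD.
\end{lemma}

\begin{proof}
Passing to a quotient, assume $A\subseteq(\mn,\tau)$. Take approximations $(\psi_k,\varphi_k=\sum_{i=0}^n\varphi_k^i)$ with $\psi_k$ asymptotically multiplicative. Let $a$ be $\tau$-compact and $\gamma>0$. Let $g\ge0$ be continuous, zero near $0$, and equal to $1$ on $[\gamma,\infty)$. If $e_k$ is the support of $(\psi_k(a)-\gamma)_+$, then $\varphi_k^i(e_k)\le g(a)+\ve_k$ with $\ve_k\to0$.

Choose $\eta_k\to0$ that eventually exceeds $\ve_k$, for each pair $(a,\gamma)$ in a countable dense set. Put $\varphi_k'=\sum_i(\varphi_k^i-\eta_k)_+$, using the order zero functional calculus. The support of $(\varphi_k^i(e_k)-\eta_k)_+$ is eventually subequivalent to that of $g(a)$. So the elements $\varphi_k'((\psi_k(a)-\gamma)_+)$ eventually have supports of bounded trace. They converge in norm to $(a-\gamma)_+$, so their traces converge as well.

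Now $\tau\varphi_k'$ is a trace on the range algebra of $\psi_k$. Discard the matrix blocks on which it is infinite. Approximating the other weights by multiples of one number $\lambda_k$ gives \eqref{eq:qd}.
\end{proof}

\begin{lemma}\label{lem:factor}
To show that all traces of a separable $A$ are QD, it suffices to consider maps $\pi$ for which $\mn=\pi(A)''$ is a factor with separable predual.
\end{lemma}

\begin{proof}
Cut $\pi$ by the unit of the weak closure of the $\tau$-compact elements of $\pi(A)$. This weak closure has separable predual, so we may disintegrate it into factors $(\mn_x,\tau_x)$ generated by representations $\pi_x$. Given finitely many pairs $(a,\gamma)$, the vector of values $\tau((\pi(a)-\gamma)_+)$ is the integral of the corresponding vectors for $(\pi_x,\tau_x)$. It is thus approximated by a finite positive combination of them. Take the corresponding direct sum of matrix models.
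\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Clearly (1) implies (2). Kernels of factor representations of separable algebras are primitive. So (2) implies (3) by \cite[Theorem 5.3]{KW} and Lemmas \ref{lem:nec} and \ref{lem:factor}.

Assume (3) and let $n=\dn A$. Fix $\ve>0$ and a finite set $F\ni1$ of contractions in $A$. There are a finite $F'\subseteq A$ and $\delta>0$ with the following property. Let $\pi$ be a unital representation on $\mh$, and let $W$ be a finite rank positive contraction with $\|[W,\pi(a)]\|<\delta$ for $a\in F'$. Then there are two families $\mathcal Q_1,\mathcal Q_2$, each consisting of orthogonal projections under the support of $W$, and numbers $t_Q\in[0,1]$, such that
\begin{equation}\label{eq:diag}
\Big\|W^{1/2}\pi(a)W^{1/2}-\sum_{i=1,2}\ \sum_{Q\in\mathcal Q_i}t_Q\,Q\pi(a)Q\Big\|<\ve\qquad(a\in F).
\end{equation}
Indeed, otherwise we could apply Proposition \ref{prop:two} to a sequence of counterexamples and lift the spectral projections of $W_1$ and $W_2$, a contradiction.

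Take an $(n+1)$-coloured approximation $(\psi,\varphi)$, accurate to $\ve$ on $F$, with $\psi$ very nearly of order zero. Write a matrix block of $\psi$ as $\psi_j=V^*\pi(\cdot)V$ by Stinespring's theorem, and put $W=VV^*$. The element
\begin{multline*}
V^*[W,\pi(a)]^*[W,\pi(a)]V=\psi_j(a^*)\psi_j(1)\psi_j(a)-\psi_j(a^*)\psi_j(a)\psi_j(1)\\
-\psi_j(1)\psi_j(a^*)\psi_j(a)+\psi_j(1)\psi_j(a^*a)\psi_j(1)
\end{multline*}
vanishes for order zero maps, so here it is small, uniformly in $j$. Using both $a$ and $a^*$, we see that $[W^2,\pi(a)]$ is small, and hence so is $[W,\pi(a)]$. Thus we may assume \eqref{eq:diag} for every block.

Let $V=W^{1/2}v$ be the polar decomposition. Let $\psi'$ be the direct sum of the compressions $Q\pi(\cdot)Q$ over all blocks and both families. For $i=1,2$ the map $(x_Q)_{Q\in\mathcal Q_i}\mapsto\sum t_Qv^*x_Qv$ is c.p.c.\ of order zero. Composing these maps with $\varphi$ gives a map $\varphi'$ with $2(n+1)$ colours, and $\|\varphi'\psi'(a)-a\|\le(n+2)\ve$ on $F$. Since $\psi'$ is unital, $\|\varphi'\|\le1+(n+2)\ve$. Rescaling $\varphi'$ gives $\dr A\le2n+1$.
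\end{proof}

\subsection{A F\o lner Criterion}

The next argument adapts Schafhauser's proof \cite{Sch} of the Tikuisis--White--Winter theorem to unbounded traces.

\begin{proposition}\label{prop:folner}
Let $A$ be a separable, unital, nuclear, QD C*-algebra satisfying the UCT. Suppose that $A$ generates a semifinite factor $(\mn,\tau)$ with separable predual. Suppose also that there are projections $P_k\uparrow1$ in $\mn$ of finite trace such that $\|[P_k,u]\|_2\to0$ for all $u$ in a set of unitaries generating $A$. Then $A$ is $\tau$-QD.
\end{proposition}

\begin{proof}
Each $P_k\mn P_k$ is a hyperfinite finite factor. Compose $a\mapsto P_kaP_k$ with the trace preserving expectation onto a sufficiently large matrix subalgebra $M_{n_k}$. This gives unital c.p.\ maps $\sigma_k$ with $\|\sigma_k(ab)-\sigma_k(a)\sigma_k(b)\|_2\to0$ on a dense $*$-subalgebra. They satisfy \eqref{eq:qd} with $\lambda_k=\tau(P_k)/n_k$, because $\tau((P_kaP_k-\gamma)_+)\to\tau((a-\gamma)_+)$. After taking multiples we may assume that $R=(\lceil1/\lambda_k\rceil)$ is infinite.

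Let $\sigma:A\to\mm=\prod_\omega M_{n_k}$ be the induced map, and regard $\mm$ as a corner of $\mb$. Then $\sigma$ is multiplicative modulo $J_s$ for some infinite $s\ll R$. Let $q\in\mm$ have rank $s$, and put $B=q\mm q$. Let $E$ be the hereditary subalgebra of $\mm$ generated by $C^*(\sigma(A),q)\cap J_s$. It is $\sigma$-unital, it is multiplied by $\sigma(A)$, and it contains $q$ as a full element. So $\sigma$ defines an extension of $A$ by $E$. The image of its class in $KK^1(A,\mm)$ is zero, because $\sigma$ takes values in $\mm$.

We claim that $K_*(E)\cong K_*(B)\to K_*(\mm)$ is split injective. Both $K_1$-groups vanish. The $K_0$-groups consist of the elements of the ultrapower of $\Z$ bounded by a constant multiple of $s$, respectively of $(n_k)$. As $s$ is infinite, reduction modulo all integers maps both groups onto the profinite completion $\widehat\Z$, and the two kernels are rational vector spaces. A complement to the smaller kernel in the larger one is a complement to $K_0(B)$ in $K_0(\mm)$. This proves the claim. By naturality of the UCT, $KK^1(A,E)\to KK^1(A,\mm)$ is injective. So our extension has class zero.

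Let $\rho$ be the direct sum of a faithful representation of $A$ and the zero representation, both of infinite multiplicity, on $\ell^2$. By Kasparov's theorem \cite[Theorem 6]{Kas}, $\rho\otimes1$ is absorbing on $\ell^2\otimes B$. Hence there are compact operators $k(a)$ on the Hilbert $B$-module $Eq\oplus(\ell^2\otimes B)$ such that
\[
\widehat\sigma(a)=\big(\sigma(a)\oplus(\rho(a)\otimes1)\big)+k(a)
\]
is a $*$-homomorphism on that module. The same formula defines a $*$-homomorphism on the $\mm$-module $\mm\oplus(\ell^2\otimes q\mm)$. Indeed, its multiplicative defects are compact operators of the first module, and they vanish there.

Since $A$ is QD, there are finite rank projections $f_j\uparrow1$ that asymptotically commute with $\rho(A)$. The projections $1\oplus(f_j\otimes q)$ then asymptotically commute with $\widehat\sigma(A)$. The corresponding compressions are asymptotically multiplicative c.p.c.\ maps into ultraproducts of matrix algebras. Each agrees with $\sigma\oplus0$ up to elements of $J_s$, and these do not affect the limits \eqref{eq:qd} along $\omega$. Lift the compressions by the Choi--Effros theorem and pass to a diagonal sequence.
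\end{proof}

\section{Actions on Tori}\label{sec:tori}

Let $G$, $M$ and $r$ be as in Theorem \ref{thm:main}, with $r\ge1$. Put $C=C_G(M)$ and $\Gamma=G/C$. Then $\Gamma$ acts faithfully on the torus $X=\widehat M=V/\Lambda$, where $V=\mathrm{Hom}(M,\R)$ and $\Lambda=\mathrm{Hom}(M,\Z)$.

\subsection{Coordinates}

By the Lie--Kolchin--Mal'cev theorem, $\Gamma$ has a normal finite index subgroup $\Gamma_0$ whose commutator subgroup is unipotent. By irreducibility, that commutator subgroup is trivial. Hence $\Gamma_0$ spans a number field $K$, and $\Q\Lambda$ is one dimensional over $K$. We identify $V$ with $\bigoplus_vK_v$, the sum over the archimedean places, on which $\Gamma_0\le\mathcal O_K^\times$ acts by multiplication. Then
\begin{equation}\label{eq:star}
\text{a nonzero vector in $\Q\Lambda$ has no zero coordinate.}
\end{equation}

Call $v$ \emph{neutral} if $|\gamma|_v=1$ for all $\gamma\in\Gamma_0$. By Kronecker's theorem some place is not neutral. Write $x=x_c+x_h$ and $V=V_c\oplus V_h$ for the splitting into neutral and non-neutral coordinates. The group $\Gamma$ normalizes $K$, so it permutes the summands $K_v$ by similarities and preserves this splitting. It has compact closure on $V_c$. So, after rescaling coordinates, it permutes the numbers $|x_v|$ with $v$ neutral. Put
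\[
|x|=\max_v|x_v|,\qquad\Nm(x)=\prod_{v\text{ not neutral}}|x_v|^{[K_v:\R]}.
\]
The function $\Nm$ is $\Gamma_0$-invariant.

Let $X_0\le X$ be the sum of the torsion subgroup and the image of $V_c$. By \eqref{eq:star},
\begin{equation}\label{eq:X0}
\text{if $x_h\neq0$ and $\Nm(x)=0$, then the image of $x$ is not in $X_0$.}
\end{equation}
For a finite invariant subgroup $T\le X$, define
\[
\mt(R,\rho)=T+\{x\in V:|x_c|\le R,\ |x_h|\le\rho\}\subseteq X.
\]
Given $T$ and $R$, the map $(t,x)\mapsto t+x$ onto this tube is injective for small $\rho$, again by \eqref{eq:star}. The set $\mt(R,0)$ is $\Gamma$-invariant.

\emph{For the rest of this section assume $r\ge2$.} We use Wang's extension of Berend's theorem (\cite{Wang}, main theorem with $S=\emptyset$). It states that, for a faithful action of $\Z^r$ on $X$ with $r\geq 2$ that contains an automorphism all of whose nonzero powers are irreducible, every point outside $X_0$ has dense orbit.

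This applies to every torsion free finite index subgroup $\Gamma_1\le\Gamma_0$. Indeed, the elements with a nonzero power in a given proper subfield of $K$ form a subgroup of infinite index, and finitely many such subgroups cannot cover $\Gamma_1$. For such a $\Gamma_1$ and each non-neutral $v$, fix $\gamma_v\in\Gamma_1$ with $|\gamma_v|_v>2$. Let $\kappa$ be the largest of the operator norms of the $\gamma_v$.

\begin{lemma}\label{lem:closed}
Every proper closed $\Gamma$-invariant set $Y\subseteq X$ lies in some $\mt(R,0)$.
\end{lemma}

\begin{proof}
By Wang's theorem $Y\subseteq X_0$. So the closed invariant set $Y-Y$ also lies in $X_0$. Suppose that vectors $x^{(n)}\to0$ with $x^{(n)}_h\ne0$ project into $Y-Y$. Apply a suitable $\gamma_v$ to $x^{(n)}$ until the norm of its $V_h$-part first lies in $[1,\kappa]$. A limit point of the resulting vectors has $x_h\ne0$ and $\Nm(x)=0$, and it projects into $Y-Y$. This contradicts \eqref{eq:X0}.

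So nearby points of $Y$ differ by a small vector in $V_c$. By compactness, $Y$ is covered by finitely many bounded $V_c$-discs centered in $X_0$.
\end{proof}

\subsection{F\o lner Sets}

\begin{proposition}\label{prop:dyn}
Let $U\ne\emptyset$ be open and $\Gamma$-invariant, with $X\setminus U\subseteq\mt(R-1,0)$. Let $\mu$ be a $\Gamma$-invariant Borel measure that is finite on compact subsets of $U$. Put $\mt_k=\mt(R,2^{-k})$. Then $\mu(X\setminus\mt_k)<\infty$, and $\mu(\mt_k\,\triangle\,g\mt_k)\to0$ for all $g\in\Gamma$.
\end{proposition}

\begin{proof}
The first assertion holds because $\mt_k$ is a neighborhood of $X\setminus U$. Choose $\Gamma_1$ fixing $T$ pointwise. Choose $\rho>0$ so small that $\mt'=\mt(R+1,\kappa\rho)$ is an embedded tube.

\emph{Step 1: reduction to coordinate hyperplanes.} The set $\mt_k\,\triangle\,g\mt_k$ is covered by a bounded number of shells $\mt_j\setminus\mt_{j+1}$, with $|j-k|$ bounded. Fix a large $j$ and a non-neutral $v$. Consider the points $t+x$ of the $j$th shell with $|x_v|=|x_h|$. Apply $\gamma_v$ to each of them until $|x_h|$ first reaches $\rho$. The resulting map is injective, since $|\gamma_v|_v>2$ while $|x_v|\in(2^{-j-1},2^{-j}]$ initially. It is piecewise given by group elements, so it preserves $\mu$. Its range lies in the compact set
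\[
Z_j=T+\{x:|x_c|\le R,\ \rho\le|x_h|\le\kappa\rho,\ \Nm(x)\le2^{-j}\}\subseteq U.
\]
It therefore suffices to show that $\mu(\bigcap_jZ_j)=0$.

Fix $t\in T$ and a set $S$ of places that contains one non-neutral place and omits another. Let $V_S^\times=\prod_{v\in S}K_v^\times$ and $\iota(x)=t+x$. Finitely many sets $\iota(V_S^\times)$ cover $\bigcap_jZ_j$, and we show that each is null.

The map $\iota$ is injective on $V_S^\times$ by \eqref{eq:star}. All points in its range have dense $\Gamma_1$-orbits by \eqref{eq:X0}, so they lie in $U$. Thus $\mu$ pulls back to a Radon measure $\nu$ on the group $V_S^\times$. It is invariant under the closure $H$ of the image of $\Gamma_1$ in $V_S^\times$. Let $m_H$ be Haar measure on $H$, and put $O=X\setminus\mt(R,\rho/2)$. Note that $\mu(O)<\infty$.

\emph{Step 2: orbits spend infinite time in $O$.} We show that
\begin{equation}\label{eq:inf}
m_H\{h:\iota(hx)\in O\}=\infty\qquad\text{for all }x\in V_S^\times.
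\end{equation}
Let $\mathfrak h\subseteq V$ be the Lie algebra of $H$. We first claim that, for $z\in V_S^\times$ with $\iota(z)\notin\mt'$, the Lebesgue measure of
\[
E(z)=\{\xi\in\mathfrak h:|\xi|\le2,\ \iota(e^\xi z)\in O\}
\]
is bounded below independently of $z$. If $\mathfrak h=0$, we use counting measure and this is clear.

Points outside $\mt'$ are at distance at least $\eta=\min(1,\rho/2)$ from $X\setminus O$. The preimage of $\mt'$ in $V$ is a locally finite disjoint union of compact sets of diameter at most some $b$. Let $\ell=|\xi_0z|$ be the maximum of $|\xi z|$ over the unit ball of $\mathfrak h$.

If $\ell\le32b$, then $|e^\xi z-z|\le96b|\xi|$ for $|\xi|\le1$. So $E(z)$ contains a ball of fixed radius.

If $\ell>32b$, put $\delta=16b/\ell<1/2$. For $|\xi|\le1$ consider the path $s\mapsto e^{\xi+s\xi_0}z$, $0\le s\le1$. Its speed is at most $e^2\ell$. Its values at times $\delta$ apart are at distance at least $e^{-2}\delta\ell/2>b$. So in each time interval of length $\delta$ its image under $\iota$ leaves $\mt'$, and hence spends time at least $\min(\delta/2,\eta/(e^2\ell))$ in $O$. Summing over $\lfloor1/\delta\rfloor$ intervals gives a lower bound independent of $z$ and $\xi$. Integrating over $\xi$ proves the claim.

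The orbit of $\iota(x)$ is dense, while the image under $\iota$ of a compact set is nowhere dense. So the set of $h\in H$ with $\iota(hx)\notin\mt'$ is not relatively compact. We can therefore apply the claim in infinitely many disjoint translates of $\exp\{|\xi|\le2\}$. This gives \eqref{eq:inf}.

\emph{Step 3.} For compact $L\subseteq V_S^\times$, Fubini's theorem and invariance give
\begin{align*}
\int_Lm_H\{h:\iota(hx)\in O\}\,d\nu(x)&=\int_{\iota^{-1}(O)}m_H\{h:h^{-1}y\in L\}\,d\nu(y)\\
&\le m_H(H\cap LL^{-1})\,\mu(O)<\infty.
\end{align*}
By \eqref{eq:inf}, $\nu(L)=0$.
\end{proof}

\section{Reduction to Primitive Quotients}\label{sec:red}

We keep the notation of Section \ref{sec:tori}, with $r\ge1$. We identify $C^*(M)$ with $C(X)$, and write $u_g$ for the canonical unitaries in any quotient of $C^*(G)$. The group $G$ is virtually polycyclic; see \cite{Seg} for the standard facts about such groups.

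Cohomology of a nilpotent group vanishes on finite dimensional modules without nonzero invariant vectors \cite{Rob}. By restriction to a nilpotent finite index subgroup, $H^2(G/M,M\otimes\Q)=0$. So the identity of $M$ extends to a cocycle
\[
\beta:G\to M\otimes\Q,\qquad\beta(gh)=\beta(g)+g\beta(h).
\]
On $C$ it is a $G$-equivariant homomorphism. Its kernel $N$ in $C$ is normal in $G$ and meets $M$ trivially.

\subsection{Primitive Quotients}

We use the following form of Clifford theory. Let $A$ be a primitive quotient of $C^*(G)$. Let $G$ act through a finite group on a compact metrizable space $\Omega$, and let $C(\Omega)\to A$ be unital and equivariant. Invariant functions are central, hence scalar, so this map is supported on one finite orbit. Let $p$ be the projection at a point of that orbit, and let $H$ be the stabilizer of the point. Then
\begin{equation}\label{eq:cliff}
A\cong M_k(pAp),
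\end{equation}
and $pAp$ is a primitive quotient of $C^*(H)$ via $g\mapsto pu_g$. A finite index subgroup $H\supseteq M$ satisfies the same hypotheses as $G$, with the same $r$.

\begin{lemma}\label{lem:small}
Let $r\ge2$, and let $A$ be a primitive quotient of $C^*(G)$ in which $C(X)$ does not embed. Then $\dr A<\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:closed}, the spectrum of $C(X)$ in $A$ lies in some $\mt(R,0)$. Apply \eqref{eq:cliff} to the map $t+x\mapsto(t,(|x_v|)_v)$. We may then assume that the spectrum lies in a $G$-invariant torus $\{t+x:x\in V_c,\ |x_v|=a_v\}$, where $G$ fixes $t$.

On this torus define unitaries $z_v=x_v/a_v$ for $a_v\ne0$, and $\chi_\xi=e^{2\pi ix(\xi)}$ for $\xi\in M\otimes\Q$. The cocycle identity shows that $u_g'=\chi_{-\beta(g)}u_g$ is a representation of $G$. It is scalar on $M$. Let $L$ be the finitely generated group generated by all $u_g'$ and $z_v$. It generates $A$.

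Modulo scalars, the $u'_g$ permute the commuting unitaries $z_v^{\pm1}$, and a finite index subgroup fixes them. So $L$ is virtually nilpotent modulo scalars, and hence virtually nilpotent. Apply Theorem \ref{thm:EGM}.
\end{proof}

Let $\Delta$ be the subgroup of elements of $G$ with finite conjugacy class. It is finitely generated and meets $M$ trivially. It has a free abelian finite index subgroup $Z$ that is normal in $G$. The group $G$ acts on $Z$ through a finite group, and $M$ acts trivially.

\begin{lemma}\label{lem:big}
Suppose that $Z$ is central in $G$. Let $A$ be a primitive quotient of $C^*(G)$ in which $C(X)$ embeds and $Z$ acts by a faithful character $\chi$. Then $A$ has a faithful tracial state, satisfies the UCT and is QD. Moreover, every nonzero ideal of $A$ meets $C(X)$ nontrivially.
\end{lemma}

\begin{proof}
Let $B$ be the quotient of $C^*(G)$ by the relations $u_z=\chi(z)$. It is a twisted group C*-algebra of the amenable group $G/Z$. So it satisfies the UCT \cite{BL}, and its canonical trace $\tau_0$ is faithful.

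Call a tracial state $\tau$ on $B$ \emph{regular} if $\tau(u_m)=0$ for all $m\in M\setminus\{1\}$. Every quotient of $B$ in which $C(X)$ embeds has a regular trace: extend the Haar state of $C(X)$ and average over $G$.

We claim that a regular trace $\tau$ vanishes at $u_g$ for $g\notin\Delta$. We follow the method of Carey and Moran \cite{CM}. By Bessel's inequality, $\tau(u_g)=0$ whenever $g$ has infinitely many conjugates $g_j$ with $\tau(u_{g_j^{-1}g_k})=0$ for $j\ne k$. Let $G_0\supseteq M$ be normal of finite index, with $G_0/M$ nilpotent. For a normal subgroup $L$ put $L_0=L$ and $L_{i+1}=[G_0,L_i]$. Then $L_i\subseteq M$ for large $i$. There are three cases.
\begin{itemize}
\item If $g\notin C$, use its conjugates by $M$.
\item If $g\in C_i\setminus N$, use downward induction on $i$, starting from $C_i\subseteq M$. The $G_0$-orbit of $\beta(g)$ is infinite. Conjugates $g_j$ under $G_0$ with distinct values of $\beta$ satisfy $g_j^{-1}g_k\in C_{i+1}\setminus N$.
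\item If $g\in N_i\setminus\Delta$, again use downward induction, starting from $N_i=\{1\}$. If the $G_0$-conjugates of $g$ meet infinitely many cosets of $\Delta$, we can arrange $g_j^{-1}g_k\in N_{i+1}\setminus\Delta$. Otherwise two of them differ by some $z\in Z\setminus\{1\}$. Then $\tau(u_g)=\chi(z)\tau(u_g)$, so $\tau(u_g)=0$.
\end{itemize}
This proves the claim.

The span $F$ of $\{u_g:g\in\Delta\}$ in $B$ is a finite dimensional C*-algebra. Let $p$ be the sum of a $G$-orbit of minimal central projections of $F$. Then $p$ is central in $B$, and $pF$ has a unique $G$-invariant tracial state. By the claim, $pB$ has at most one regular trace. The trace $\tau_0(p\,\cdot)/\tau_0(p)$ is regular, because $\Delta\cap M=\{1\}$, and it is faithful on $pB$. Hence $C(X)$ embeds in no proper quotient of $pB$.

Being primitive, $A$ is a quotient of one such $pB$, so $A=pB$. The UCT passes to direct summands. Finally, a separable nuclear UCT algebra with a faithful trace is QD \cite{TWW}.
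\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

That (2) implies (3) is \cite[Theorem 5.3]{KW}. The final assertion follows from Theorems \ref{thm:gen} and \ref{thm:EW}.

\subsubsection*{Proof that \textup{(1)} implies \textup{(2)}}
If $r=0$, then $G$ is virtually nilpotent and Theorem \ref{thm:EGM} applies. Let $r\ge2$. By Theorems \ref{thm:EW} and \ref{thm:gen}, it suffices to show that every primitive quotient $A$ of $C^*(G)$ has finite decomposition rank. We use induction on $h(G)$.

By \eqref{eq:cliff} with $\Omega=\widehat Z$, we may pass to a finite index subgroup and assume that $Z$ acts by an invariant character $\chi$. If $\ker\chi$ is nontrivial, then it is infinite and meets $M$ trivially, and we apply the induction hypothesis to $G/\ker\chi$. So assume that $\chi$ is faithful. Then $Z$ is central. By Lemma \ref{lem:small} we may assume that $C(X)$ embeds in $A$, so Lemma \ref{lem:big} applies.

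We verify condition (3) of Theorem \ref{thm:gen} for $A$. By Lemmas \ref{lem:big} and \ref{lem:small}, all proper primitive quotients of $A$ have finite decomposition rank. In view of Lemmas \ref{lem:nec} and \ref{lem:factor}, only faithful irreducible representations and faithful factor representations remain.

The algebra $A$ is infinite dimensional and has a faithful tracial state. So the range of a faithful irreducible representation contains no nonzero compact operator. Since $A$ is QD, such a representation is QD by Voiculescu's theorem.

Now let $A$ generate a semifinite factor $(\mn,\tau)$ with separable predual. If $A$ has no nonzero $\tau$-compact elements, there is nothing to prove. Otherwise, by Lemma \ref{lem:big}, the ideal they span meets $C(X)$ in $C_0(U)$, with $U$ nonempty, open and invariant. The invariant measure $\mu(E)=\tau(1_E)$ is finite on compact subsets of $U$. By Lemma \ref{lem:closed} we can choose $T$ and $R$ as in Proposition \ref{prop:dyn}. Put $P_k=1_{X\setminus\mt_k}\in\mn$. These projections have finite trace, and
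\[
\|[P_k,u_g]\|_2^2=\mu(\mt_k\,\triangle\,g\mt_k)\to0.
\]
They increase to $1_{X\setminus\mt(R,0)}$, which is central and nonzero, and hence equals $1$. By Proposition \ref{prop:folner}, $A$ is $\tau$-QD. Theorem \ref{thm:gen} now gives $\dr A<\infty$.

\subsubsection*{Proof that \textup{(3)} implies \textup{(1)}}
Let $r=1$. We produce a Fredholm operator of nonzero index; for $\Z^d\rtimes\Z$ compare \cite{E2}. Replacing $G$ by $G/N$ and $M$ by $C/N\cong\beta(C)$, we may assume $C=M$. Let $\alpha\in\Gamma_0$ generate an infinite cyclic normal subgroup of $\Gamma$. Let $\Gamma^+$ be its centralizer. The elements of $\Gamma^-=\Gamma\setminus\Gamma^+$ invert $\alpha$.

We first find a torsion point $q\ne0$ that is fixed by no element of $\Gamma^-$. Let $F_n\le X$ be the group of fixed points of $\alpha^n$. Its order is $\prod|\lambda^n-1|$, the product over the eigenvalues of $\alpha$. No eigenvalue is a root of unity, and some eigenvalue has modulus greater than $1$. By equidistribution, $|F_n|$ grows exponentially along a subsequence.

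For $\sigma\in\Gamma^-$, let $E_\sigma$ be the group of its fixed points in $F_n$. Then $E_\sigma\cap\alpha E_\sigma\subseteq F_2$, so $|E_\sigma|^2\le|F_n||F_2|$. There are $O(n)$ distinct groups $E_\sigma$. For suitable $n$ they cannot cover $F_n\setminus\{0\}$, and this gives $q$.

Lift $q$ to $V$, delete the coordinates with $|\alpha|_v<1$, and let $x\in X$ be the image of the result. As $n\to+\infty$, $\alpha^nx-\alpha^nq\to0$. As $n\to-\infty$, $\alpha^nx$ approaches the image $Y$ of a fixed closed ball in $V_c$. By \eqref{eq:star} and the choice of $q$, the compact sets $\Gamma^+q$ and $\Gamma^-q\cup Y$ are disjoint. Choose $f\in C(X)$ equal to $1$ near the first and $0$ near the second.

Let $\pi$ be the representation on $\ell^2(\Gamma)$ induced from the character $x$. Then $\pi(f)$ is multiplication by $f(\gamma x)$. Up to finite rank, it is the projection onto the span of the basis vectors $c\alpha^n$, where $n\ge0$ and $c$ runs through a transversal of $\Gamma^+/\langle\alpha\rangle$. If $g\in G$ lifts $\alpha$, then $\pi(u_gf+1-f)$ is Fredholm of index $-[\Gamma^+:\langle\alpha\rangle]$. So $\pi$ is not QD. \qed

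\subsection{Proof of Proposition \ref{prop:sharp}}

The orbit below is modeled on the non-homogeneous orbit closures of Maucourant \cite{Mau} and Lindenstrauss and Wang \cite{LW}.

Write $X=\widehat{\mathcal O_K}=V/\Lambda$ with $V=\bigoplus_{i=0}^rK_{v_i}$. Choose a nonzero torsion point $q\in X$, and write a lift of it as $x_0+\dots+x_r$ with $x_i\in K_{v_i}$. Let $x=(x_1,\dots,x_r)\in X^r$. The closed invariant sets
\[
L_0=\{y\in X^r:y_1+\dots+y_r\in\Gamma q\},\qquad L_i=\{y\in X^r:y_i=0\}\quad(1\le i\le r)
\]
have empty intersection. Extend $\lambda_i(\gamma)=\log|\gamma|_{v_i}$ linearly to $\Gamma\otimes\R=\R^r$. Then $\operatorname{dist}(\gamma x,L_i)=O(e^{\lambda_i(\gamma)})$. By Dirichlet's unit theorem, $\min_i\lambda_i\to-\infty$ at infinity, and $\max_i\lambda_i\ge0$.

So $\gamma x$ accumulates only on $Y=\bigcup_iL_i$, and the orbit map defines a compact $\Gamma$-space $\Omega=\Gamma\sqcup Y$. We obtain an extension
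\[
0\to\mathcal K(\ell^2\Gamma)\to C(\Omega)\rtimes\Gamma\to C(Y)\rtimes\Gamma\to0.
\]
It suffices to show that its index map is nonzero. For then the representation induced from $x$ has a Fredholm matrix of nonzero index over its range.

Let $\Omega_\Gamma$ and $Y_\Gamma$ be the mapping tori, with $[z,a+\gamma]=[\gamma z,a]$. Then $\Omega_\Gamma\setminus Y_\Gamma=\R^r$. By the Connes--Thom isomorphism, the index map is the boundary map into $K^r(\Omega_\Gamma,Y_\Gamma)\cong\Z$.

Choose $\vartheta\in C_c(\R^r)_+$ whose $\Gamma$-translates sum to $1$, and put
\[
\Phi_i[z,a]=\sum_\gamma\vartheta(a-\gamma)\operatorname{dist}(\gamma z,L_i).
\]
The sum $\sum_i\Phi_i$ is bounded below. Normalizing gives a map $\Phi:(\Omega_\Gamma,Y_\Gamma)\to(\Sigma,\partial\Sigma)$, where $\Sigma$ is the $r$-simplex. On $\R^r$ its $i$th coordinate is $O(e^{\lambda_i(a)})$. The same bound holds for the homeomorphism $a\mapsto\big(e^{\lambda_i(a)}/\sum_je^{\lambda_j(a)}\big)_i$ from $\R^r$ onto the open simplex. So the linear homotopy between the two maps tends uniformly to $\partial\Sigma$ at infinity.

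Hence $\Phi^*:K^r(\Sigma,\partial\Sigma)\to K^r(\Omega_\Gamma,Y_\Gamma)$ is an isomorphism. The boundary map of $(\Sigma,\partial\Sigma)$ is onto. By naturality, so is the index map. \qed

\end{document}
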